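\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\supp}{\operatorname{supp}}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill{\it QED}\medskip}

\title{Nonlinear Stability of Einstein Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An Einstein cluster is a static, spherically symmetric spacetime filled with
stars on circular geodesics. We show that it is nonlinearly stable against
spherically symmetric perturbations in the Einstein-Vlasov system if its mass
function satisfies $6m(r)<r$ for all $r>0$. If $m$ is Lipschitz and $6m(r)>r$
somewhere, it is nonlinearly unstable. In the stable case the cluster minimizes
the ADM mass at a fixed distribution of angular momentum, and the perturbed
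solutions exist for all time. The central redshift is not restricted.
\end{abstract}

\section{Introduction}

In general relativity a spherical cluster of stars which move without
collisions is described by a metric
\[
ds^2=-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2+r^2d\Omega^2
\]
and a phase space density $f=f(t,x,v)\geq0$, $x,v\in\R^3$, which is invariant
under simultaneous rotations of $x$ and $v$. We set the rest mass of a star, the
speed of light and the gravitational constant equal to one, and write
\[
r=|x|,\quad w=\frac{x\cdot v}{r},\quad L=|x\times v|^2,\quad
\gamma=\sqrt{1+|v|^2}.
\]
With a dot for $\partial_t$ and a prime for $\partial_r$, the Einstein-Vlasov
system reads
\begin{gather}
\partial_tf+e^{\mu-\lambda}\frac v\gamma\cdot\nabla_xf
-\bigl(\dot\lambda w+e^{\mu-\lambda}\mu'\gamma\bigr)\frac xr\cdot\nabla_vf=0,
\label{vlasov}\\
e^{-2\lambda}=1-\frac{2m}r,\qquad m(t,r)=4\pi\int_0^r\rho(t,s)\,s^2ds,
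\label{lambda}\\
\mu'=e^{2\lambda}\Bigl(\frac m{r^2}+4\pi rp\Bigr),\qquad\mu(t,\infty)=0,
\label{mu}\\
\dot\lambda=-4\pi re^{\lambda+\mu}j,\label{lambdadot}\\
e^{-2\lambda}\Bigl(\mu''+(\mu'-\lambda')\bigl(\mu'+\tfrac1r\bigr)\Bigr)
-e^{-2\mu}\bigl(\ddot\lambda+\dot\lambda(\dot\lambda-\dot\mu)\bigr)=8\pi p_T.
\label{second}
\end{gather}
Here $\rho$, $j$, $p$ and $p_T$ are the integrals over $v$ of $f$ times
$\gamma$, $w$, $w^2/\gamma$ and $L/(2r^2\gamma)$, respectively.

In 1939 Einstein \cite{E} found the static solutions in which every star moves
on a circle. Their mass function $m_0(r)$ can be prescribed, subject to
$3m_0<r$, and their phase space density is a singular measure, concentrated on
\begin{equation}\label{circ}
w=0,\qquad L=L_0(r):=\frac{r^2m_0(r)}{r-3m_0(r)}.
\end{equation}
An analysis of small radial oscillations, which goes back to Gilbert \cite{Gi},
predicts stability if $6m_0<r$. It treats the cluster as a family of nested
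shells which never meet. However, oscillating shells do cross in general, and
the shell description then breaks down \cite{Ga}. Whether the criterion governs
the nonlinear dynamics has therefore remained open.

We answer this question for the system (\ref{vlasov})--(\ref{second}), in which
orbits may cross freely. If $\max m_0/r<1/6$, smooth spherically symmetric data
near the cluster launch global solutions which remain near it
(Theorem~\ref{stable}). If $\max m_0/r>1/6$ and $m_0$ is Lipschitz, this fails
(Theorem~\ref{unstable}). Since the cluster is a singular measure, closeness of
the matter is meant in the weak sense, and no estimate may depend on
$\|f\|_\infty$. We do not treat the borderline case $\max m_0/r=1/6$ or
perturbations without symmetry.

The argument runs as follows. Section~2 fixes the clusters and their
perturbations. The conserved quantities which we use are the ADM mass and the
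distribution of $L$. In Section~3 we observe that, under the constraint
$6m\le r$, the ADM mass decreases when the angular momenta are sorted so as to
increase outwards. Once they are sorted, each star has least energy on its
circular orbit. The two facts combine into one identity for the quantity
$re^{-\lambda}$. In Section~4 we deduce that the cluster is the unique minimizer
of the ADM mass and that all minimizing sequences converge to it. This does not
yet give stability, because the ADM mass controls neither the fastest stars nor
the ratio $m/r$ near the center. Section~5 supplies a bound on the momenta which
is uniform in time and depends only on an upper bound for $m$. Stability then
follows by a continuity argument in Section~6. The last section contains the
instability result.

Some comments on earlier work are in order. The motion of nested shells was
studied by Datta \cite{D}, Bondi \cite{B} and Gair \cite{Ga}. Simulations by
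Olabarrieta \cite{O} place the onset of collapse close to $\max m_0/r=1/6$.
Einstein clusters are also used as models of dark matter halos \cite{BH,ABK}.
For smooth steady states which decrease with the particle energy, coercivity and
linear (in)stability are proved in \cite{HR,HLR}; see the review \cite{R}. Those
results do not apply to (\ref{circ}). From the Newtonian theory we take two
ideas. One is to deduce stability from the convergence of minimizing sequences,
with Casimir functionals that depend on $L$, as Guo and Rein do in \cite{GR}.
The other is the use of rearrangements, as in \cite{LMR}. The use of
(\ref{second}) to remove pointwise matter terms along characteristics is due to
Andr\'easson \cite{A1,A2}, and integrating the force along monotone pieces of an
orbit is a device of Horst \cite{H}. Smooth solutions which approximate dust
solutions are constructed, in a different situation, in \cite{AR}.

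\section{Preliminaries; Clusters and Their Perturbations}

A {\em regular datum} is a nonnegative, spherically symmetric function
$\mathring f\in C^1_c(\R^6)$ with $2m<r$. We use the following theorem of Rein
and Rendall \cite{RR}. A regular datum launches a unique classical solution of
(\ref{vlasov})--(\ref{second}) on a maximal interval $[0,T[$, with $f(t)$
compactly supported, and $T=\infty$ if $\gamma$ is bounded on $\supp f(t)$
uniformly in $t<T$.

Along the characteristics of (\ref{vlasov}), which we also call stars, $L$ is
constant and
\begin{equation}\label{char}
\dot r=e^{\mu-\lambda}\frac w\gamma,\qquad
\dot w=-\dot\lambda w-e^{\mu-\lambda}\mu'\gamma
+e^{\mu-\lambda}\frac L{r^3\gamma}.
\end{equation}
The measure $e^\lambda f\,dx\,dv$ counts the stars and is transported by this
flow. Let $\nu$ be its image under $(x,v)\mapsto(r,w,L)$. We abbreviate
\[
k=e^{-\lambda}=\sqrt{1-2m/r},\qquad A=A(L,r)=\sqrt{1+L/r^2},
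\]
so that $\gamma=\sqrt{A^2+w^2}$. Equations (\ref{lambda}) and (\ref{mu}) become
\begin{align}
m(R)&=\int_{r\le R}k\gamma\,d\nu,\label{mnu}\\
(\mu+\lambda)(R)&=-\int_{r>R}\frac{\gamma+w^2/\gamma}{kr}\,d\nu.\label{munu}
\end{align}
We put
\[
M=m(\infty),\qquad N(R)=\nu\{r\le R\},\qquad F(s)=\nu\{L\le s\}.
\]
The ADM mass $M$ and the function $F$ are conserved.

By a {\em state} we mean a finite measure $\nu$ on
$]0,\infty[\times\R\times[0,\infty[$ for which $N$ is absolutely continuous,
together with a bounded function $m$ which satisfies $2m<r$ and (\ref{mnu}).

\medskip\noindent
{\bf Assumptions on the cluster:} The function $m_0:[0,\infty[\to[0,\infty[$
satisfies:
\begin{itemize}
\item[(E1)] $m_0$ is absolutely continuous and nondecreasing, and
$m_0(r)=M_0>0$ precisely for $r\ge R_0$.
\item[(E2)] $m_0(r)\le C_0r^\alpha$ for some $C_0>0$ and $\alpha>1$.
\item[(E3)] $x_0:=\max_{r>0}m_0(r)/r<1/3$.
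\end{itemize}
Gaps, a hollow core, and central density cusps $r^{-a}$ with $a<2$ are allowed.
Define
\[
U(m,L,r)=\sqrt{(1-2m/r)(1+L/r^2)}.
\]
The {\em Einstein cluster} is the state $(\nu_0,m_0)$ in which $\nu_0$ is the
image of $dN_0=dm_0/U(m_0,L_0,r)$ under $r\mapsto(r,0,L_0(r))$. Its metric is
given by (\ref{lambda}) and (\ref{munu}), and the points (\ref{circ}) are
equilibria of (\ref{char}). If $0<3m<q$ and $L=q^2m/(q-3m)$, then
\begin{equation}\label{dU}
\partial_rU^2(m,L,r)=\frac{2m}{r^4}\,(r-q)\Bigl(r-\frac{3m}{1-3m/q}\Bigr).
\end{equation}
Thus $r=q$ is a nondegenerate local minimum of $U(m,L,\cdot)$ if $6m<q$, and a
nondegenerate local maximum if $6m>q$.

The distance of a state from the cluster is
\[
d=\sup_\phi\int\phi\,d(\nu-\nu_0)+\sup_{r>0}|m(r)-m_0(r)|,
\]
where $\phi$ ranges over the functions of $(r,w,L)$ with $|\phi|\le1$ and
Lipschitz constant at most $1$. The first term metrizes weak convergence. We
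write $d(f)$ for the state induced by $f$.

Given $P_0\ge1$, $R_1,K>0$ and $\beta>1$, let $\F=\F(P_0,R_1,K,\beta)$ be the
set of regular data with
\begin{equation}\label{class}
\supp\mathring f\subset\{r\le R_1,\ \gamma\le P_0\},\qquad
F(\ell^2)\le K\ell^\beta\ \mbox{ for }\ell>0.
\end{equation}
The second condition limits the number of stars on nearly radial orbits. We
write $\F_0$ for the class with
\[
P_0=2(1-3x_0)^{-1/2},\quad R_1=R_0+1,\quad K=2C_0^{1/(1+\alpha)},\quad
\beta=\frac{2\alpha}{1+\alpha}.
\]

Two approximations are needed. First, extend $m_0$ by zero to $r<0$ and let
$m_\sigma$ be its convolution with a smooth probability density supported in
$]\sigma,2\sigma[$. Then $m_\sigma\le m_0$ and
$m_\sigma'\in C_c^\infty(]\sigma,\infty[)$. The function $m_\sigma$ defines a
cluster, whose angular momentum we call $L_\sigma$. As $\sigma\to0$ we have
$m_\sigma\to m_0$ and, by (E2), $m_\sigma/r\to m_0/r$ uniformly. Hence this
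cluster converges to $(\nu_0,m_0)$ in $d$.

Second, call a state {\em cold} if its mass function $\bar m$ satisfies
$\bar m'\in C_c^\infty(]0,\infty[)$ and its measure is concentrated on
$w=\bar w(r)$, $L=\bar L(r)$ with smooth $\bar w,\bar L$. Fix a nonzero,
nonnegative $\varphi\in C_c^\infty(]0,1[)$ and put
\begin{equation}\label{warm}
\mathring f_\eta=c_\eta(r)\,
\varphi\Bigl(\frac{w-\bar w(r)}\eta\Bigr)\,
\varphi\Bigl(\frac{L-\bar L(r)}\eta\Bigr),
\end{equation}
where $c_\eta\in C_c^\infty(]0,\infty[)$ is chosen such that $\mathring f_\eta$
has mass function $\bar m$. This is a regular datum, and its state converges to
the cold state as $\eta\to0$.

\begin{lemma}\label{dense}
The class $\F_0$ contains data with arbitrarily small $d(\mathring f)$.
\end{lemma}

\begin{proof}
Apply (\ref{warm}) to the cluster $m_\sigma$, with $\sigma$ small and then
$\eta$ small. On that cluster $\gamma\le(1-3x_0)^{-1/2}$, which gives the
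support condition. A star at radius $q$ has $L\ge L_\sigma(q)\ge qm_\sigma(q)$.
If $L\le\ell^2$, then by (E2),
\[
m_\sigma(q)^{1+\alpha}\le C_0\bigl(qm_\sigma(q)\bigr)^\alpha
\le C_0\ell^{2\alpha}.
\]
Since $k\gamma\ge1/\sqrt3$, the number of such stars is at most
$\sqrt3\,C_0^{1/(1+\alpha)}\ell^\beta$.
\end{proof}

\section{Sorting and Comparison}

In this section and the next we assume $x_0<1/6$. We label the stars of the
cluster by the number $n$ of stars below them. Let $\bar N=N_0(\infty)$, and for
$0<n\le\bar N$ put
\[
\hat r(n)=\min\{r\mid N_0(r)=n\},\quad\hat m=m_0(\hat r),\quad
\hat L=L_0(\hat r),\quad\hat e=U(\hat m,\hat L,\hat r).
\]
For $n>\bar N$ put $\hat m=M_0$, $\hat L=L_*:=L_0(R_0)$ and $\hat e=0$. At $n=0$
put $\hat m=\hat L=\hat e=0$. With $\hat x=\hat m/\hat r\le x_0$ we have
$\hat e=(1-2\hat x)/\sqrt{1-3\hat x}\le1$ on $]0,\bar N]$, and
\[
\hat m(n)=\int_0^n\hat e\le n,\qquad n\ge0.
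\]
The function $r^2m/(r-3m)$ increases strictly in $m>0$, and in $r$ for $r>6m$.
Hence $\hat L$ increases strictly on $]0,\bar N]$. It follows that $F_0$ is
continuous and that, for $N\ge0$,
\begin{equation}\label{top}
\bigl|\{0<n\le N\mid\hat L(n)>s\}\bigr|=
\begin{cases}(N-F_0(s))_+,&s<L_*,\\0,&s\ge L_*.\end{cases}
\end{equation}
Let $r_-(n)=3\hat m/(1-3\hat x)<\hat r(n)$. By (\ref{dU}), for $0<n<\bar N$,
\begin{equation}\label{well}
\mbox{$U(\hat m,\hat L,\cdot)$ decreases strictly on $[r_-,\hat r]$ and
increases strictly on $[\hat r,\infty[$.}
\end{equation}

Now fix any state $(\nu,m)$ with $6m\le r$. We compare it with the cluster at
equal numbers of enclosed stars. Define the following functions of $r$:
\begin{gather*}
\tilde m=\hat m(N),\qquad\tilde L=\hat L(N),\qquad
\tilde k=\sqrt{1-2\tilde m/r},\\
D=r(\tilde k-k)=\frac{2(m-\tilde m)}{k+\tilde k},\qquad
g=U(\tilde m,\tilde L,r)-\hat e(N).
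\end{gather*}
Since $k^2\ge2/3$, equation (\ref{mnu}) gives
\begin{equation}\label{apriori}
\tilde m(R)\le N(R)\le\int_{r\le R}\gamma\,d\nu\le\sqrt{3/2}\,m(R)
\le\frac R{\sqrt{24}}.
\end{equation}
In particular $3/4\le k,\tilde k\le1$ and $|D|\le r/4$.

\begin{lemma}\label{barrier}
There is $\tau>0$, depending only on the cluster, with the following property.
If $D(r)\ge-\tau$, then $g(r)\ge0$. If in addition $0<N(r)<\bar N$, then
$r\ge r_-(N(r))$.
\end{lemma}

\begin{proof}
It suffices to prove the second assertion. The first then follows from
(\ref{well}), being trivial for $N(r)=0$ and $N(r)>\bar N$. The argument below
and (\ref{well}) also cover $N(r)=\bar N$.

By (E2), $\hat x^\alpha\le C_0\hat m^{\alpha-1}$. So there is $n_1>0$ such that
$\hat x(n)\le1/8$ for $n\le n_1$. If $N(r)\le n_1$, then
$r_-\le\frac{24}5\tilde m\le r$ by (\ref{apriori}). If $N(r)>n_1$, then
$r\ge4n_1$. Put $c_0=3/(1-3x_0)<6$ and $\tau=4n_1(1/c_0-1/6)$. Since
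$D\ge-\tau$ implies $\tilde m\le m+\tau$, we obtain
$r_-\le c_0\tilde m\le c_0(r/6+\tau)\le r$.
\end{proof}

Next we introduce the weights
\[
b=\frac1{2r}\Bigl(\frac1{k\tilde k}-1\Bigr),\qquad
Z(r)=\exp\Bigl(-\int_r^\infty b\Bigr),\qquad
W(r,s)=\frac{Z(r)}{2r\sqrt{r^2+s}}.
\]
We have $0\le b\le1/(2r)$ and $b\le2(M+M_0)/r^2$. Hence $Z$ is nondecreasing,
and
\begin{equation}\label{weights}
e^{-2(M+M_0)/r}\le Z\le1,\qquad
-\partial_rW=\Bigl(\frac1r+\frac r{r^2+s}-b\Bigr)W\ge\frac W{2r}.
\end{equation}
Note that $W=Z\,\partial_sA(s,r)$ is the cost of a unit of $L$ at radius $r$.
Because it decreases in $r$, sorting lowers the mass.

Choose $\delta>0$ with $\sup_s|F(s)-F_0(s)|\le\delta$. The failure of the state
to be sorted is measured by
\begin{gather*}
G(R,s)=\nu\{r\le R,\ L>s\}-\bigl|\{0<n\le N(R)\mid\hat L(n)>s\}\bigr|
+\delta\,1_{\{s<L_*\}},\\
\Gamma(R)=\int_0^\infty W(R,s)\,G(R,s)\,ds.
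\end{gather*}
The first term in $G$ is at least $(N(R)-F(s))_+$. Therefore (\ref{top}) shows
that $G\ge0$. Finally, let $r_\delta=(\delta\sqrt{L_*})^{1/2}$ and, for
$R\ge r_\delta$,
\begin{equation}\label{Q}
Q(R)=\int_{r_\delta<r\le R}Z(\gamma-A)\,d\nu
+\int_{r_\delta}^R\frac{Zg}{\tilde k}\,dN
+\int_{r_\delta}^R\!\int_0^\infty G\,|\partial_rW|\,ds\,dr.
\end{equation}

\begin{lemma}\label{compare}
Assume $2r_\delta<\tau$. Then $D\ge-2r_\delta$ and $g\ge0$ on
$[r_\delta,\infty[$, so all three integrands in (\ref{Q}) are nonnegative.
Moreover,
\begin{align}
Q(\infty)&\le M-M_0+\delta+2r_\delta,\label{coercive}\\
Z(R)D(R)&\le r_\delta+\Gamma(R)+Q(\infty),\qquad R\ge r_\delta.\label{upper}
\end{align}
\end{lemma}

\begin{proof}
Differentiating $(rk)^2=r^2-2mr$, and the same relation for $\tilde k$, gives
\[
(rk)'=\frac12\Bigl(k+\frac1k\Bigr)-\frac{m'}k,\qquad
(r\tilde k)'=\frac12\Bigl(\tilde k+\frac1{\tilde k}\Bigr)
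-\frac{\tilde m'}{\tilde k}.
\]
Subtracting, we find $D'=-bD+m'/k-\tilde m'/\tilde k$, that is,
\[
(ZD)'=Z\Bigl(\frac{m'}k-\frac{\tilde m'}{\tilde k}\Bigr).
\]
By (\ref{mnu}), $dm/k$ is the radial marginal of $\gamma\,d\nu$. Also,
\[
\frac{d\tilde m}{\tilde k}=\frac{\hat e(N)}{\tilde k}\,dN
=\Bigl(A(\tilde L,r)-\frac g{\tilde k}\Bigr)dN.
\]
Thus the increment of $ZD$ from $r_\delta$ to $R$ equals the first two terms of
$Q(R)$ plus
\[
\int_{r_\delta<r\le R}Z\bigl(A(L,r)-A(\tilde L,r)\bigr)\,d\nu
=\int_0^\infty\!\int_{r_\delta}^RW(r,s)\,\partial_rG(r,s)\,dr\,ds.
\]
Here we used $Z\,(A(L,r)-1)=\int_0^LW\,ds$, and that $N$ maps the measure $dN$
to Lebesgue measure. An integration by parts in $r$ yields the identity
\begin{equation}\label{identity}
Z(R)D(R)=Z(r_\delta)D(r_\delta)-\Gamma(r_\delta)+\Gamma(R)+Q(R).
\end{equation}
For $r\le r_\delta$ we have $A(L,r_\delta)\le\gamma$. Hence by (\ref{apriori}),
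\[
0\le\Gamma(r_\delta)\le Z(r_\delta)\Bigl(\int_{r\le r_\delta}\gamma\,d\nu
+\frac{\delta\sqrt{L_*}}{r_\delta}\Bigr)\le\frac54\,r_\delta Z(r_\delta).
\]
Together with $|D(r_\delta)|\le r_\delta/4$ and the monotonicity of $Z$ this
gives
\begin{equation}\label{lower}
Z(R)D(R)\ge-2r_\delta Z(R)+Q(R).
\end{equation}

As long as $D\ge-\tau$ on $[r_\delta,R]$, Lemma~\ref{barrier} shows that
$Q(R)\ge0$, and then $D(R)\ge-2r_\delta>-\tau$. Since $D$ is continuous and
$D(r_\delta)>-\tau$, this holds for all $R\ge r_\delta$. As $R\to\infty$ we have
$Z\to1$ and $D\to M-\hat m(N(\infty))$. Since $N(\infty)\ge\bar N-\delta$, this
limit is at most $M-M_0+\delta$, and (\ref{lower}) implies (\ref{coercive}).
The bound (\ref{upper}) follows from (\ref{identity}).
\end{proof}

\section{Minimizers of the ADM Mass}

\begin{theorem}\label{minimizer}
Let $m_0$ satisfy (E1)--(E3) with $x_0<1/6$.
\begin{itemize}
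\item[(a)] Every state with $6m\le r$ and $F=F_0$ has $M\ge M_0$. Equality holds
only for the Einstein cluster.
\item[(b)] Let $(\nu_i,m_i)$ be states with $6m_i\le r$,
$\sup_s|F_i(s)-F_0(s)|\to0$ and $\limsup M_i\le M_0$. Then their distance $d$
from the cluster tends to zero.
\end{itemize}
\end{theorem}

\begin{proof}
The inequality in (a) is (\ref{coercive}) with $\delta\to0$. The case of
equality is (b) for a constant sequence. For (b) we may pass to subsequences.
We apply Lemma~\ref{compare} with $\delta_i\to0$ and obtain $M_i\to M_0$ and
$Q_i(\infty)\to0$. By (\ref{weights}) the functions $Z_i$ are bounded away from
zero on each interval $[a,\infty[$, $a>0$, uniformly in $i$.

\smallskip\noindent
{\em The radii.} Let $r_i(n)=\min\{r\mid N_i(r)=n\}$. For $0<n<\bar N$ this is
defined for large $i$, and $r_i(n)\ge4n$ by (\ref{apriori}). In the second term
of (\ref{Q}) we use $n=N_i(r)$ as the variable. It shows that
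\[
U(\hat m(n),\hat L(n),r_i(n))-U(\hat m(n),\hat L(n),\hat r(n))\to0
\]
in $L^1_{loc}(]0,\bar N[)$, and hence almost everywhere along a subsequence. By
Lemmas~\ref{barrier} and \ref{compare}, $r_i(n)\ge r_-(n)$ for large $i$. So
(\ref{well}) implies $r_i(n)\to\hat r(n)$ almost everywhere. Since also
$N_i(\infty)\to\bar N$, the radial marginals converge weakly. As $N_0$ is
continuous, $N_i\to N_0$ and $\tilde m_i\to m_0$ uniformly.

\smallskip\noindent
{\em The momenta.} The third term of (\ref{Q}) and (\ref{weights}) show that
$G_i\to0$ in $L^1_{loc}$, and hence almost everywhere along a subsequence.
Therefore
\[
\nu_i\{r\le R,\ L>s\}\to\bigl|\{0<n\le N_0(R)\mid\hat L(n)>s\}\bigr|
=\nu_0\{r\le R,\ L>s\}
\]
for almost all $(R,s)$. Thus the $(r,L)$-marginals converge weakly. In
particular, up to a set of arbitrarily small $\nu_i$-measure, $(r,L)$ stays in a
compact subset of $\{r>0\}$. There $\gamma-A$ is bounded away from zero if $|w|$
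is. The first term of (\ref{Q}) now gives $\nu_i\{|w|>\epsilon\}\to0$ for each
$\epsilon>0$. Hence $\nu_i\to\nu_0$ weakly.

\smallskip\noindent
{\em The mass function.} By (\ref{weights}),
\[
\int_{r_{\delta_i}}^\infty\frac{\Gamma_i(r)}{2r}\,dr\le Q_i(\infty)\to0.
\]
With (\ref{upper}) and $D_i\ge-2r_{\delta_i}$ this implies $D_i\to0$, and so
$m_i\to m_0$, in $L^1_{loc}(]0,\infty[)$. The $m_i$ are nonnegative and
nondecreasing, $M_i\to M_0$, and $m_0$ is continuous. Therefore the convergence
is uniform.
\end{proof}

\section{A Bound on the Momenta}

The equation for $\dot w$ in (\ref{char}) contains the pointwise values of $j$
and $p$, over which we have no control. They can be removed by a change of the
unknown. Write
\[
w=A\sinh\theta,\qquad\gamma=A\cosh\theta,\qquad\omega=e^{\mu-\lambda},
\]
and define
\[
\Pi(t,r)=4\pi\int_r^\infty se^{2\lambda}j\,ds,\qquad
\kappa=e^{\mu+\lambda}\Bigl(8\pi p_T+4\pi(\rho-p)-\frac{2m}{r^3}\Bigr).
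\]

\begin{lemma}\label{rapidity}
Along a characteristic on which $r>0$,
\begin{equation}\label{theta}
\dot r=\omega\tanh\theta,\qquad
\frac d{dt}\bigl(\theta+\Pi(t,r)\bigr)
=\frac{\omega L}{r(r^2+L)}+\int_r^\infty\kappa\,ds.
\end{equation}
Moreover, $\frac d{dt}\Pi(t,0)=\int_0^\infty\kappa\,ds$.
\end{lemma}

\begin{proof}
In terms of $\theta$ the second equation in (\ref{char}) reads
\begin{equation}\label{theta0}
\dot\theta=-\dot\lambda\tanh\theta-\omega\mu'+\frac{\omega L}{r(r^2+L)}.
\end{equation}
By (\ref{lambda}) and (\ref{mu}),
$e^{-2\lambda}(\mu'-\lambda')/r=4\pi(p-\rho)+2m/r^3$. Hence (\ref{second}) is
equivalent to
\[
\partial_r(\omega\mu')-\partial_t(\dot\lambda/\omega)=\kappa.
\]
By (\ref{lambdadot}), $\Pi=-\int_r^\infty\dot\lambda/\omega\,ds$. It follows
that
\[
\partial_r\Pi=\dot\lambda/\omega,\qquad
\partial_t\Pi=\omega\mu'+\int_r^\infty\kappa\,ds.
\]
Adding $\partial_t\Pi+\dot r\,\partial_r\Pi$ to (\ref{theta0}) gives
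(\ref{theta}). The last assertion holds because $\mu'(t,0)=0$.
\end{proof}

\begin{lemma}\label{momenta}
There are $\epsilon_0>0$ and $P\ge P_0$, depending only on $m_0$, $P_0$ and
$R_1$, with the following property. Let a solution start from a regular datum
supported in $\{r\le R_1,\ \gamma\le P_0\}$. Assume that for $0\le t\le T_1$,
\[
6m(t,r)\le r,\qquad m(t,r)\le m_0(r)+\zeta(r),
\]
where $\zeta\ge0$ and $\int_0^\infty\zeta(r)r^{-2}dr\le\epsilon_0$. Then
$\gamma\le P$ on $\supp f(t)$ for $0\le t\le T_1$.
\end{lemma}

\begin{proof}
Put
\[
B=1+\int_0^\infty\frac{m_0}{r^2}\,dr,\qquad\omega_0=\frac23e^{-3B},\qquad
\epsilon_0=\frac{\omega_0}{32}.
\]
Then $\int_0^\infty m'r^{-1}dr=\int_0^\infty mr^{-2}dr\le B$. We use
$e^{2\lambda}\le3/2$, $|j|\le\rho$, $p+2p_T\le\rho$ and
$(\mu+\lambda)'=4\pi re^{2\lambda}(\rho+p)$ to get
\[
|\Pi|\le2B,\qquad-3B\le\mu+\lambda\le0,\qquad\omega_0\le\omega\le1,\qquad
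-\frac{2m}{r^3}\le\kappa\le\frac{2m'}{r^2}.
\]
Consequently
\[
\Bigl|\int_r^\infty\kappa\,ds\Bigr|\le
h(r):=4\int_r^\infty\frac{m_0+\zeta}{s^3}\,ds,\qquad
\int_0^\infty h\,dr\le4B.
\]
By dominated convergence $r\int_r^\infty m_0s^{-3}ds\to0$ as $r\to0$. So there
is $r_1>0$, depending only on $m_0$, such that $rh(r)\le\omega_0/4$ for
$r\le r_1$.

It suffices to consider stars with $L>0$, since they are dense in the support.
They never reach $r=0$. Let $\vartheta=\theta+\Pi(t,r)$ and $\theta_*=2B+1$. If
$|\vartheta|\ge\theta_*$, then $\theta$ has the sign of $\vartheta$ and
$|\theta|\ge1$, so $|\dot r|\ge\omega/2$. Initially
$|\vartheta|<\Theta_0:=\theta_*+\ln(2P_0)$.

\smallskip\noindent
{\em Ingoing motion.} On a time interval where $\vartheta\le-\Theta_0$ we have
$\dot r\le-\omega_0/2$. By (\ref{theta}),
$\dot\vartheta\ge-h(r)\ge(2/\omega_0)h(r)\dot r$ there. Integrating from the
last time at which $\vartheta=-\Theta_0$, we find that always
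\[
\vartheta\ge-\Theta_1,\qquad\Theta_1:=\Theta_0+8B/\omega_0.
\]

\noindent
{\em Passage near the center.} Let $r_L=\min\{r_1,\sqrt L,r(0)\}$. Consider a
time interval on which $r\le r_L$ and which begins with $r=r_L$. On it
\[
\dot\vartheta\ge\frac\omega{2r}-\frac{\omega_0}{4r}\ge\frac\omega{4r},\qquad
\frac d{dt}\ln r=\frac\omega r\tanh\theta
\ge-4\dot\vartheta\,1_{\{\vartheta<\theta_*\}}.
\]
As $\vartheta$ increases and is at least $-\Theta_1$, we conclude that always
$r\ge r_Le^{-4(\theta_*+\Theta_1)}$. Since $\sqrt L\le r(0)P_0\le R_1P_0$,
\[
A\le A_1:=1+e^{4(\theta_*+\Theta_1)}P_0\max\{1,R_1/r_1\}.
\]

\noindent
{\em Outgoing motion.} On a time interval where $\vartheta\ge\Theta_0$ we have
$\dot r\ge\omega/2$, and hence
\[
\dot\vartheta\le2\dot r\Bigl(\frac L{r(r^2+L)}+\frac{h(r)}{\omega_0}\Bigr).
\]
The integral of $L/(s(s^2+L))$ over $s\ge r$ equals $\ln A(L,r)$. Thus always
$\vartheta\le\Theta_1+2\ln A_1$.

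\smallskip
Altogether, $\gamma=A\cosh\theta\le P:=A_1\cosh(\Theta_1+2\ln A_1+2B)$.
\end{proof}

\section{Dynamical Stability}

\begin{theorem}\label{stable}
Let $m_0$ satisfy (E1)--(E3) with $x_0<1/6$, and let $\F=\F(P_0,R_1,K,\beta)$
with arbitrary $P_0\ge1$, $R_1,K>0$ and $\beta>1$. Then there is $P>0$, and for
every $\epsilon>0$ there is $\delta>0$, such that the following holds. If
$\mathring f\in\F$ and $d(\mathring f)<\delta$, then the solution of the
Einstein-Vlasov system with $f(0)=\mathring f$ is global, and for all $t\ge0$,
\[
d(f(t))<\epsilon,\qquad6m(t,r)\le r,\qquad\gamma\le P\ \mbox{ on }\supp f(t).
\]
\end{theorem}

\begin{proof}
Take $P$ and $\epsilon_0$ from Lemma~\ref{momenta} and put
\[
\zeta(r)=\min\bigl\{\epsilon,\ 2PK(2Pr)^\beta\bigr\}.
\]
Since $\beta>1$, we may decrease $\epsilon$ so that
$\int_0^\infty\zeta r^{-2}dr\le\epsilon_0$ and $\zeta(r)\le(1/6-x_0)r$.

By Theorem~\ref{minimizer}(b) there is $\delta_1>0$ such that every state with
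\begin{equation}\label{near}
6m\le r,\qquad M\le M_0+\delta_1,\qquad\sup_s|F(s)-F_0(s)|\le\delta_1
\end{equation}
has $d\le\epsilon/2$. Because $F_0$ is continuous, weak convergence to $\nu_0$
implies uniform convergence of $F$ to $F_0$. Hence there is
$\delta\le\epsilon/2$ such that $d(\mathring f)<\delta$ implies the last two
inequalities in (\ref{near}). They concern conserved quantities, so they hold on
the whole interval of existence $[0,T[$.

Suppose that on some interval $[0,T_1]$ we have $d(f(t))\le\epsilon$ and
$\gamma\le2P$ on $\supp f(t)$. A star within radius $r$ then has $L\le(2Pr)^2$.
By (\ref{mnu}), (\ref{class}) and the conservation of $F$,
\begin{equation}\label{core}
m(t,r)\le2P\,N(t,r)\le2PK(2Pr)^\beta.
\end{equation}
Also $m\le m_0+\epsilon$. Therefore $m\le m_0+\zeta\le r/6$.
Lemma~\ref{momenta} now gives $\gamma\le P$, and (\ref{near}) gives
$d(f(t))\le\epsilon/2$, on $[0,T_1]$.

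These improved bounds hold at $t=0$. Both $d(f(t))$ and the maximum of $\gamma$
on $\supp f(t)$ are continuous in $t$. So the bounds hold on $[0,T[$, and the
continuation criterion implies $T=\infty$.
\end{proof}

\begin{corollary}
In Theorem~\ref{stable} the number $\delta$ can be chosen such that in addition
\[
|\lambda(t,r)-\lambda_0(r)|+|\mu(t,r)-\mu_0(r)|<\epsilon,\qquad t,r\ge0,
\]
where $\lambda_0,\mu_0$ are the metric functions of the cluster.
\end{corollary}

\begin{proof}
Consider a sequence of states $f_i(t_i)$ as in the theorem, with $d\to0$. By
(\ref{core}) and (E2), $m_i/r\to m_0/r$ uniformly, and hence
$\lambda_i\to\lambda_0$ uniformly. In (\ref{munu}) the stars with $r\le a$
contribute at most $Ca^{\beta-1}$, again by (\ref{core}). For $r>a$ the
integrand is bounded on the supports, so weak convergence gives
$\mu_i+\lambda_i\to\mu_0+\lambda_0$ pointwise. These functions are monotone and
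vanish at infinity, and the limit is continuous. Thus the convergence is
uniform.
\end{proof}

\noindent
{\bf Remark:} Let $0<x<1/6$, and take $m_0=xr^2$ on $[0,1]$ and $m_0=xr$ on
$[1,R_0]$. Then $e^{-\mu_0(0)}\ge R_0^{x/(1-2x)}$. So there are nonlinearly
stable clusters with arbitrarily large central redshift.

\section{Instability}

Now assume that $m_0$ is Lipschitz and $1/6<x_0<1/3$. We construct a motion of
nested shells which leaves the cluster, and then show that smooth solutions
follow it. The motion belongs to the class of \cite{D,B}; it is of the type
called coasting in \cite{Ga}.

Since $m_0/r$ rises from $0$ to above $1/6$, there is $q_*<R_0$ with
$6m_0(q_*)>q_*$ and $m_0(q)>m_0(q_*)$ for all $q>q_*$. Choose a compact interval
$I\subset\,]0,R_0[$ with $q_*$ in its interior, and $x_1>1/6$, such that
$x_1\le m_\sigma(q)/q\le x_0$ on $I$ for all small $\sigma$. We label the shells
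of the cluster $m_\sigma$ by their radius $q$ and put
$E(q)=U(m_\sigma(q),L_\sigma(q),q)$.

\begin{lemma}\label{coasting}
There is $\epsilon_*>0$ such that for all small $\sigma$ there is a smooth
family of cold states, defined for $t\le0$, with the following properties.
\begin{itemize}
\item[(a)] The shell $q$ has radius $R(t,q)\ge q$, encloses the mass
$m_\sigma(q)$, and has $L=L_\sigma(q)$ and $k\gamma=E(q)$. Moreover, $R=q$ for
$q\notin I$, and $\partial_qR\ge1/2$.
\item[(b)] The shells move according to (\ref{char}), and
(\ref{lambda})--(\ref{second}) hold.
\item[(c)] As $t\to-\infty$ the state converges to the cluster $m_\sigma$. At
$t=0$ its mass function $\bar m$ satisfies
$\sup_r|\bar m(0,r)-m_0(r)|\ge2\epsilon_*$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof constants do not depend on $\sigma$. By (\ref{dU}), for $q\in I$
and $|\xi|\le\xi_1$ with some $\xi_1>0$,
\[
1-\frac{U^2(m_\sigma,L_\sigma,q+\xi)}{E^2}=\xi^2H(q,m_\sigma(q),\xi)^2,
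\]
where $H$ is a smooth positive function which is independent of $\sigma$. Let
$\chi$ be smooth and supported in the interior of $I$, with $0\le\chi\le1$ and
$\chi(q_*)=1$. We put $R=q+\xi(t,q)$ and $\tanh\theta=\xi H$, with
$\xi=\theta=0$ outside $I$, and solve
\begin{gather*}
\partial_t\xi=a\,\xi,\qquad\xi(0,q)=\epsilon\chi(q),\qquad
a:=e^Y\Bigl(1-\frac{2m_\sigma}R\Bigr)H,\\
Y(t,q):=-\int_q^\infty\frac{1+\tanh^2\theta}{R-2m_\sigma}\,dm_\sigma,
\end{gather*}
for $t\le0$, where $0<\epsilon<\xi_1$. This is an ordinary differential equation
in $C(I)$. On $I$ we have $-C\le Y\le0$, and so $a\ge c>0$. Hence the solution
exists for all $t\le0$ and $0\le\xi\le\epsilon e^{ct}$. Differentiating the
equation in $q$ shows that it is smooth.

The $m_\sigma$ are uniformly Lipschitz, so $|\partial_qY|\le C$ and
$|\partial_qa|\le C(1+|\partial_q\xi|)$ on $I$. From
$\xi=\epsilon\chi\exp(-\int_t^0a)$ we get
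\[
|\partial_q\xi(t)|\le C\epsilon\,e^{ct}(1+|t|)
\Bigl(1+\sup_{t\le t'\le0}|\partial_q\xi(t')|\Bigr).
\]
We fix $\epsilon$, independently of $\sigma$, so small that this implies
$|\partial_q\xi|\le1/2$.

Define the cold state at time $t$ by placing $dm_\sigma(q)/E(q)$ stars at
$r=R(t,q)$, with $L=L_\sigma(q)$ and $w=A\sinh\theta$, and by
$\bar m(t,R(t,q))=m_\sigma(q)$. By the definition of $\theta$ we have
$k\gamma=U\cosh\theta=E$. So (\ref{mnu}) holds, and (a) is proved.

For this state $j=\rho\tanh\theta$ and $p=\rho\tanh^2\theta$. Hence (\ref{mu})
gives $\mu+\lambda=Y$ at $r=R$, and the equation for $\xi$ says that
$\partial_tR=\omega\tanh\theta$. Since $\bar m$ is constant along the shells,
(\ref{lambdadot}) follows. Differentiating $U\cosh\theta=E$ along a shell with
$\theta\ne0$ yields
\[
\dot\theta=-\omega\,\partial_r\ln U
=-e^{\mu+\lambda}\frac{\bar m}{r^2}+\frac{\omega L}{r(r^2+L)}.
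\]
On the other shells $\xi\equiv0$, and both sides vanish. This equation is
(\ref{theta0}), because the terms with $j$ and $p$ cancel there. Thus the stars
move on geodesics and their number is conserved, so the energy-momentum tensor
is divergence free. The contracted Bianchi identity then gives the remaining
field equation (\ref{second}). This proves (b).

The convergence in (c) follows from $\xi\le\epsilon e^{ct}$. Finally,
$\bar m(0,q_*+\epsilon)=m_\sigma(q_*)\le m_0(q_*)$. So we may take
$2\epsilon_*=m_0(q_*+\epsilon)-m_0(q_*)>0$.
\end{proof}

\begin{lemma}\label{follow}
Fix $\sigma$ and $T>0$. Let $f$ be the solution whose datum at time $-T$ is
obtained by (\ref{warm}) from the cold state of Lemma~\ref{coasting} at that
time. If $\eta$ is small, then $f$ exists on $[-T,0]$, and
$|m-\bar m|\le C\eta$ there.
\end{lemma}

\begin{proof}
Constants may now depend on $\sigma$ and $T$, but not on $\eta$. Bars refer to
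the cold solution, to which Lemma~\ref{rapidity} applies by
Lemma~\ref{coasting}(b). We pair each star of $f$ with the shell $q$ that has
the same radius at time $-T$. Then $|L-L_\sigma(q)|\le\eta$, and the number of
stars with label in $dq$ is $(1+O(\eta))\,dm_\sigma/E$. Put
\[
\Pi^{in}(t,r)=\Pi(t,r)-\Pi(t,0),\qquad\psi=\theta+\Pi^{in}(t,r).
\]
By Lemma~\ref{rapidity}, stars and shells satisfy, each in their own metric,
\begin{equation}\label{psi}
\dot r=\omega\tanh\theta,\qquad
\dot\psi=\frac{\omega L}{r(r^2+L)}-\int_0^r\kappa\,ds.
\end{equation}
Let
\[
\mathcal E(t)=\eta+\sup\bigl(|r-R|+|\psi-\bar\psi|\bigr),
\]
with the supremum taken over all stars. We work on a time interval on which
$\mathcal E\le\sigma/2$, $|\theta-\bar\theta|\le1$ and
$|m-\bar m|\le\sigma/100$. There all stars have $\sigma/2\le r\le C$ and
$\gamma\le C$, and $k\ge1/2$.

For both solutions the fields are given by (\ref{mnu}), (\ref{munu}) and
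\begin{align}
\Pi^{in}(y)&=-\int_{r\le y}\frac w{kr}\,d\nu,\label{pinu}\\
\int_0^y\kappa\,ds&=\int_{r\le y}\frac{ke^{\mu+\lambda}}{r^2}
\Bigl(\frac L{r^2\gamma}+\gamma-\frac{w^2}\gamma\Bigr)d\nu
-2\int_0^ye^{\mu+\lambda}\frac m{s^3}\,ds.\label{kappanu}
\end{align}
The integrands are smooth functions of $r,\theta,L,m$ and, in (\ref{kappanu}),
of $\mu+\lambda$. The cold solution has bounded density, and its fields are
Lipschitz in $r$. Hence replacing the condition $r\le y$ on a star by the
condition $R\le y$ on its shell changes each of these integrals by at most
$C\mathcal E$. At a fixed time define
\[
\Delta(y)=\sup_{s\le y}|m(s)-\bar m(s)|
+\sup_{\rm stars\ with\ }{}_{r\le y}|\theta-\bar\theta|.
\]
Only stars within radius $y$ enter (\ref{mnu}) and (\ref{pinu}), so
\[
|m-\bar m|(y)+|\Pi^{in}-\bar\Pi^{in}|(y)\le C\mathcal E+C\int_0^y\Delta\,dN.
\]
Since $\theta=\psi-\Pi^{in}$, the same bound holds for $\Delta(y)$. Gronwall's
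lemma in $y$ gives $\Delta\le C\mathcal E$. Then (\ref{munu}) and
(\ref{kappanu}) show that $\mu+\lambda$ and $\int_0^y\kappa$ differ from their
barred counterparts by at most $C\mathcal E$.

At time $-T$ we have $r=R$, $m=\bar m$ and $\theta-\bar\theta=O(\eta)$, so
$\mathcal E(-T)\le C\eta$. By (\ref{psi}),
\[
\mathcal E(t)\le C\eta+C\int_{-T}^t\mathcal E.
\]
Thus $\mathcal E+\Delta\le C\eta$. For small $\eta$ the three working
assumptions therefore persist up to $t=0$, or as long as the solution exists.
They bound $\gamma$, so the solution does exist up to $t=0$.
\end{proof}

\begin{theorem}\label{unstable}
Let $m_0$ be Lipschitz and satisfy (E1)--(E3) with $x_0>1/6$. Then there is
$\epsilon_*>0$ with the following property. For every $\delta>0$ there are
$T>0$ and $\mathring f\in\F_0$ with $d(\mathring f)<\delta$ such that the
solution with $f(0)=\mathring f$ exists on $[0,T]$ and
\[
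d(f(T))\ge\sup_r|m(T,r)-m_0(r)|\ge\epsilon_*.
\]
\end{theorem}

\begin{proof}
Choose $\sigma$ small, then $T$ large, and then $\eta$ small. By
Lemma~\ref{coasting}(c) the datum of Lemma~\ref{follow} then has
$d(\mathring f)<\delta$. It belongs to $\F_0$ by the proof of
Lemma~\ref{dense}: each shell keeps its mass and angular momentum, and $R\ge q$
implies that $k$ has not decreased and $\gamma=E/k$ has not increased.
Lemmas~\ref{coasting}(c) and \ref{follow} give the assertion after a shift in
time.
\end{proof}

\noindent
{\bf Remark:} The weaker condition $rm_0'/m_0+1-6m_0/r>0$ expresses that each
circular orbit is stable in the fixed metric of the cluster. It is also used as
a stability criterion, cf.\ \cite{ABK}. It holds wherever $m_0/r<1/6$, and
wherever $m_0/r<1/3$ varies slowly enough in $\ln r$. Hence it can hold
throughout a cluster with $x_0>1/6$, and Theorem~\ref{unstable} shows that it
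does not imply stability.

\end{document}
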